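# The field of point charges in a disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ unit charges, placed anywhere in the closed unit disc, generate a planar field whose average strength over the disc is smallest exactly when they form a regular polygon inscribed in the boundary. The special case in which the charges are confined to the circle was conjectured by Chui in 1971. We then give two further results. For charges on the circle, the polygon is optimal in every $L^q$ norm with every radial weight, even if the total charge may be divided unequally. For charges on an analytic Jordan curve, the least integral of the field strength converges to $4\mathsf G/\pi$ times the length of the curve, where $\mathsf G$ is Catalan's constant.

The main tool is a ratio of polynomials that preserves the Lebesgue measure, a device which Coutinho, Juliano and Spier used to bound eigenvalue gaps of decorated paths. Here such a ratio folds all the charges outside a given circle onto one point. The folded problem has an explicit solution, and a differential inequality combines the estimates for the different circles.

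## 1 Introduction

A *simple fraction* of degree $n$ is the logarithmic derivative of a polynomial $p(z)=\prod_{k=1}^n(z-z_k)$, that is,
$$f(z)=\frac{p'(z)}{p(z)}=\sum_{k=1}^n\frac1{z-z_k}.\tag{1}$$
In planar electrostatics, $|f|$ is the strength of the field generated by unit charges at $z_1,\dots,z_n$. We write $\mathbb D$ for the open unit disc, $\mathbb T$ for its boundary, $dA$ for area, and $\sigma$ for the Lebesgue measure on $\mathbb T$ with total mass $1$. For charges at the $n$th roots of unity we put
$$f_n(z)=\frac{nz^{n-1}}{z^n-1},\qquad C_n=\int_{\mathbb D}|f_n|\,dA .$$

Simple fractions with poles on $\mathbb T$ approximate every holomorphic function on compact subsets of $\mathbb D$ (see Korevaar [8]). Their behaviour in the mean over the whole disc is different. Chui [4] conjectured that $\int_{\mathbb D}|f|\,dA\ge C_n$ whenever all the $z_k$ lie on $\mathbb T$. We prove this, and we also allow the charges to leave the circle.

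**Theorem 1.** *Let $z_1,\dots,z_n$ be points of the closed unit disc, not necessarily distinct. Then*
$$\int_{\mathbb D}\Big|\sum_{k=1}^n\frac1{z-z_k}\Big|\,dA(z)\ \ge\ C_n ,$$
*with equality if and only if the points are the $n$th roots of a number of modulus one.*

Some restriction on the points is necessary, since the field disappears when the charges move off to infinity. The constants $C_n$ increase from $C_1=4$ to the limit $8\mathsf G=7.327\ldots$, where $\mathsf G$ is Catalan's constant.

The first result on the conjecture is due to Newman [10], who obtained the lower bound $\pi/18$ for charges on $\mathbb T$. By Theorem 1, the best absolute constant is $4$. Abakumov, Borichev and Fedorovskiy [1] proved the analogous statement in a class of weighted $L^2$ spaces, where the squared norm is a sum of pair interactions. The $L^1$ norm has no such expansion. Doubtsov, Tselishchev and Vasilyev [7] extended Newman's bound to unequal positive charges and to higher dimensions, and also discussed charges inside the disc. We know of no earlier proof of the conjecture, though our knowledge of the most recent literature may be incomplete.

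Our approach comes from spectral graph theory. Coutinho, Juliano and Spier [6] study the ratio $\alpha$ between the characteristic polynomials of a graph and of a vertex-deleted subgraph. The eigenvalues they need lie at unknown places on different branches of $\alpha$, but their images under $\alpha$ are known. By a theorem of Pólya and Szegő (see Letac [9]), $\alpha$ preserves the Lebesgue measure, so a computation in the image gives an inequality for the unknown points. We treat the charges in the same manner. For each circle centred at the origin, we construct a measure-preserving ratio of polynomials under which all the charges outside that circle have the same image.

For charges on $\mathbb T$, this shows that the polygon is optimal on each circle separately. That statement is false when charges may lie inside, so Theorem 1 requires two more steps. We show that the inner charges contribute with a favourable sign after the folding, and that this contribution makes up for what is lost.

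Section 2 collects the classical facts we use. Section 3 constructs the folding, and Section 4 contains the proof of Theorem 1. In Section 5 we treat all exponents, all radial weights and unequal charges on the circle, which extends the minimality theorem of [1]. In Section 6 we solve the problem asymptotically for every analytic Jordan curve.

## 2 Rational functions and the Lebesgue measure

For $a\in\mathbb C\setminus\mathbb T$ and $\zeta\in\mathbb T$, let
$$\kappa_a(\zeta)=\frac{\zeta}{\zeta-a},$$
and put $\kappa_\infty=0$. Given $f$ as in (1) and a radius $r>0$ different from every $|z_k|$, define
$$M(r)=\int_{\mathbb T}|r\zeta f(r\zeta)|\,d\sigma(\zeta)=\int_{\mathbb T}\Big|\sum_k\kappa_{z_k/r}\Big|\,d\sigma .$$
In polar coordinates,
$$\int_{\mathbb D}|f|\,dA=2\pi\int_0^1M(r)\,dr.\tag{2}$$

By a *Blaschke product* we mean a nonconstant rational function with no poles in the closed disc and with modulus one on $\mathbb T$. It maps $\mathbb D$ into itself and commutes with the reflection $a\mapsto1/\bar a$.

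The case $a=0$ of the next lemma says that a Blaschke product fixing the origin preserves $\sigma$. This is Löwner's lemma, the counterpart on the circle of the theorem of Pólya and Szegő. The general case is also classical (see [9], and the account of Aleksandrov's operator in [3]).

**Lemma 2.** *Let $b$ be a Blaschke product with $b(0)=0$. For every continuous $g:\mathbb T\to\mathbb C$ and every $a\in\mathbb C\setminus\mathbb T$,*
$$\int_{\mathbb T}(g\circ b)\,\kappa_a\,d\sigma=\int_{\mathbb T}g\,\kappa_{b(a)}\,d\sigma .$$

*Proof.* Suppose first that $|a|<1$. Trigonometric polynomials are dense, so we may take $g(\zeta)=\zeta^j$. If $j\ge0$, both sides equal $b(a)^j$ by Cauchy's formula. If $j<0$, both integrands extend holomorphically to the exterior of the disc and vanish at infinity, because $b(\infty)=\infty$. So both sides are zero.

If $|a|>1$, then $\kappa_a=\kappa_0-\overline{\kappa_{1/\bar a}}$ on $\mathbb T$. Apply the first case to $g$ at the point $0$ and to $\bar g$ at the point $1/\bar a$, and use that $b$ commutes with the reflection. ∎

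The field of a single charge is described by the function
$$K(\rho)=\int_{\mathbb T}\frac{d\sigma(\zeta)}{|1-\rho\zeta|}=\sum_{j\ge0}\gamma_j^2\rho^{2j},\qquad \gamma_j=4^{-j}\binom{2j}{j},\qquad 0\le\rho<1.$$
The series comes from Parseval's identity and the expansion $(1-x)^{-1/2}=\sum\gamma_jx^j$. Thus $K$ is $2/\pi$ times the complete elliptic integral of the first kind, and a classical evaluation gives
$$\int_0^1K(\rho)\,d\rho=\frac{4\mathsf G}{\pi}.\tag{3}$$
For $f=f_n$ we have $M(r)=nr^nK(r^n)$, so (2) yields
$$C_n=2\pi\sum_{j\ge0}\frac{\gamma_j^2}{2j+1+1/n}.\tag{4}$$
In particular $C_n$ increases to $8\mathsf G$. Polar coordinates centred at the charge give $C_1=\int_{-\pi/2}^{\pi/2}2\cos\theta\,d\theta=4$.

We will also need a standard way to move integrals against $1/|1-\rho\zeta|$ from the circle to a segment.

**Lemma 3.** *Let $0<\rho<1$, and let $\nu_\rho$ be the probability measure on $(0,\rho)$ with density $1/\big(\pi\sqrt{s(\rho-s)}\big)$. If $\varphi$ is holomorphic in a neighbourhood of the closed disc, then*
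$$\int_{\mathbb T}\frac{\varphi(\zeta)}{|1-\rho\zeta|}\,d\sigma(\zeta)=\int_0^\rho\frac{\varphi(s)}{\sqrt{1-\rho s}}\,d\nu_\rho(s).$$

*Proof.* The beta integral gives $\int s^j\,d\nu_\rho=\gamma_j\rho^j$. Expand $\varphi(z)(1-\rho z)^{-1/2}=\sum\psi_jz^j$. The right side is then $\sum\psi_j\gamma_j\rho^j$. So is the left side, because on $\mathbb T$ we have
$$\frac1{|1-\rho\zeta|}=(1-\rho\zeta)^{-1/2}\sum_{j\ge0}\gamma_j\rho^j\zeta^{-j}.\qquad∎$$

## 3 Folding the charges

Any finite set of points outside the circle can be sent to one point by a map that preserves $\sigma$. The image depends only on the product of their moduli.

**Lemma 4.** *Let $m\ge1$, let $a_1,\dots,a_m$ have modulus greater than one, and put $\rho=\prod_k|a_k|^{-1}$. There is a Blaschke product $b$ with $b(0)=0$ and $b(a_k)=1/\rho$ for all $k$.*

*Proof.* Define
$$\beta(z)=\prod_{k=1}^m\frac{a_k}{|a_k|}\cdot\frac{1-\bar a_kz}{a_k-z},\qquad b=\frac{\rho-\beta}{1-\rho\beta}.\tag{5}$$
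Then $\beta$ is a Blaschke product with $\beta(0)=\rho$ and with a pole at each $a_k$. The function $b$ is the composition of $\beta$ with an automorphism of the disc that sends $\rho$ to $0$ and $\infty$ to $1/\rho$. ∎

After the folding, one charged point remains outside the circle, and the other charges lie at unknown places inside it. We test their joint field against the direction of the field of the outer point. For $0<\rho<1$, let
$$g_\rho(\zeta)=\frac{\rho-\bar\zeta}{|1-\rho\zeta|},$$
which has modulus one on $\mathbb T$. Part (ii) below shows that an inner charge increases the value of this test wherever it lies.

**Lemma 5.** *For $0<\rho<1$, the following hold.*

(i) $\displaystyle\int_{\mathbb T}g_\rho\,\kappa_{1/\rho}\,d\sigma=\rho K(\rho)$.

(ii) $\displaystyle\operatorname{Re}\int_{\mathbb T}g_\rho\,\kappa_a\,d\sigma\ge(\sqrt2-1)\rho$ *for every $a\in\mathbb D$.*

*Proof.* Since $\kappa_{1/\rho}(\zeta)=\rho/(\rho-\bar\zeta)$, the integrand in (i) is $\rho/|1-\rho\zeta|$.

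For (ii), write $\kappa_a(\zeta)=1/(1-a\bar\zeta)$ and substitute $\bar\zeta$ for $\zeta$. Lemma 3, with $\varphi(z)=(\rho-z)/(1-az)$, gives
$$\int_{\mathbb T}g_\rho\,\kappa_a\,d\sigma=\int_0^\rho\frac{\rho-s}{(1-as)\sqrt{1-\rho s}}\,d\nu_\rho(s).$$
For $0<s<\rho$ we have $\operatorname{Re}\frac1{1-as}\ge\frac1{1+s}$ and $\sqrt{1-\rho s}\le1$. Hence the real part is at least
$$\int_0^\rho\frac{\rho-s}{1+s}\,d\nu_\rho(s)=(1+\rho)\int_0^\rho\frac{d\nu_\rho(s)}{1+s}-1=\sqrt{1+\rho}-1 .$$
The last step uses $\int(1+s)^{-1}d\nu_\rho=\sum\gamma_j(-\rho)^j=(1+\rho)^{-1/2}$. By concavity, $\sqrt{1+\rho}-1\ge(\sqrt2-1)\rho$ on $[0,1]$. ∎

We return to the charges $z_1,\dots,z_n$. For $r>0$, put
$$m(r)=\#\{k:|z_k|>r\},\qquad\rho(r)=\prod_{k:\,|z_k|>r}\frac r{|z_k|}.$$
These quantities do not depend on the arguments of the points.

**Lemma 6.** *Let $r>0$ differ from every $|z_k|$, and write $m=m(r)$ and $\rho=\rho(r)$. If $m\ge1$, then*
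$$M(r)\ge m\rho K(\rho)+(\sqrt2-1)(n-m)\rho .$$
*If $m=0$, then $M(r)\ge n$.*

*Proof.* Put $a_k=z_k/r$. If $m=0$, each $\kappa_{a_k}$ has mean $1$, and the claim follows.

Otherwise, apply Lemma 4 to the $m$ points $a_k$ outside $\mathbb T$. Since $|g_\rho\circ b|=1$ on $\mathbb T$, Lemma 2 gives
$$M(r)\ge\operatorname{Re}\sum_k\int_{\mathbb T}(g_\rho\circ b)\,\kappa_{a_k}\,d\sigma=\sum_k\operatorname{Re}\int_{\mathbb T}g_\rho\,\kappa_{b(a_k)}\,d\sigma .$$
Exactly $m$ of the points $b(a_k)$ equal $1/\rho$, and the others lie in $\mathbb D$. Now use Lemma 5. ∎

If all the charges lie on $\mathbb T$, then $m(r)=n$ and $\rho(r)=r^n$ for $r<1$. Lemma 6 then reads $M(r)\ge nr^nK(r^n)$, which by (2) already proves Chui's conjecture.

## 4 The field of charges in the disc

For general charges we cannot compare with the polygon one circle at a time. If they all lie at the origin, for instance, then $M(r)=n$, whereas $nr^nK(r^n)$ is unbounded as $r\to1$. We compare $M(r)$ with an exact derivative instead. Fix $n$, and define
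$$F(\rho)=\sum_{j\ge0}\frac{\gamma_j^2\,\rho^{2j+1}}{2j+1+1/n}.$$
By (4), this function is continuous on $[0,1]$, and $C_n=2\pi F(1)$.

**Lemma 7.** *The function $F$ has the following properties.*

(i) $\rho F'(\rho)+F(\rho)/n=\rho K(\rho)$ *for $0<\rho<1$.*

(ii) *If $n\ge2$, then $F(\rho)/n<(\sqrt2-1)\rho$ for $0<\rho\le1$.*

(iii) $F(1)<n$.

*Proof.* Part (i) follows by comparing coefficients.

From $C_1=4$ and (4) we obtain $\sum_{j\ge0}\gamma_j^2/(2j+2)=2/\pi$. Also $(2j+2)/(4j+3)\le4/7$ for $j\ge1$. So for $n\ge2$,
$$\frac{F(\rho)}{n\rho}\le\sum_{j\ge0}\frac{\gamma_j^2}{(2j+1)n+1}\le\sum_{j\ge0}\frac{\gamma_j^2}{4j+3}\le\frac13+\frac47\Big(\frac2\pi-\frac12\Big)<0.412<\sqrt2-1 .$$
This proves (ii), and also (iii) for $n\ge2$. For $n=1$ we have $F(1)=2/\pi<1$. ∎

We can now prove the main theorem, whose statement we recall.

**Theorem.** *If $z_1,\dots,z_n$ lie in the closed unit disc and $f$ is given by (1), then $\int_{\mathbb D}|f|\,dA\ge C_n$. Equality holds if and only if $p(z)=z^n-c$ with $|c|=1$.*

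*Proof.* Let $R=\max_k|z_k|$. By (2), we have to compare $\int_0^1M(r)\,dr$ with $F(1)$.

**The inequality.** The function $\rho(r)$ is continuous for $r>0$. It takes values in $(0,1)$ for $r<R$, and it equals $1$ for $r\ge R$. Away from the finitely many radii $|z_k|$, it satisfies $r\rho'=m\rho$. At every such $r\in(0,R)$, Lemma 7(i) gives
$$\frac d{dr}\big(rF(\rho(r))\big)=F(\rho)+m\rho F'(\rho)=m\rho K(\rho)+(n-m)\frac{F(\rho)}n .$$
Here $m\ge1$, so the case $m<n$ occurs only if $n\ge2$. Lemmas 6 and 7(ii) therefore imply
$$M(r)\ge\frac d{dr}\big(rF(\rho(r))\big),\quad\text{with strict inequality if }m(r)<n.\tag{6}$$
Integrate (6) over $(0,R)$, and use $M(r)\ge n$ on $(R,1)$. With Lemma 7(iii), we obtain
$$\int_0^1M(r)\,dr\ \ge\ RF(1)+n(1-R)\ \ge\ F(1).\tag{7}$$

**The case of equality.** Equality in the second step of (7) forces $R=1$. Equality in the first forces equality in (6) almost everywhere. Hence $m(r)=n$ for almost all $r\in(0,1)$, so every charge lies on $\mathbb T$. Moreover, $M(r)=nr^nK(r^n)$ for almost all $r\in(0,1)$. Now
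$$r\zeta f(r\zeta)=-\sum_{j\ge1}\Big(\sum_kz_k^{-j}\Big)r^j\zeta^j ,$$
and each Fourier coefficient of this function has modulus at most $M(r)$. Letting $r\to0$, we find that $\sum_kz_k^{-j}=0$ for $1\le j<n$. After complex conjugation, Newton's identities give $p(z)=z^n-c$, and $|c|=1$.

Conversely, each of these configurations is a rotation of the roots of unity, so it attains $C_n$. ∎

## 5 Other norms and unequal charges

In this section the charges lie on $\mathbb T$. Abakumov, Borichev and Fedorovskiy [1] showed that the polygon minimizes $\int_{\mathbb D}|f|^2\,h(1-|z|^2)\,dA$ for concave nondecreasing weights $h$ with $h(0)=0$. Among the powers $h(t)=t^\alpha$, this covers $0<\alpha\le1$. We show that neither the exponent $2$ nor the concavity is needed, and that the charges need not be equal. For exponent $2$ and equal charges, the inequality below can also be deduced from the universal optimality of regular polygons, due to Cohn and Kumar [5].

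For $q\ge1$, the inequality follows from Lemmas 2 and 4 and Hölder's inequality. To cover all $q>0$ and the case of equality, we use Jensen's formula to count the preimages of a point on all branches at once. The passage from logarithmic means to $L^q$ means is the one used by Arestov [2] for polynomial inequalities.

**Theorem 8.** *Let $z_1,\dots,z_n\in\mathbb T$, let $c_1,\dots,c_n$ be complex numbers with sum $n$, and put $f(z)=\sum_kc_k/(z-z_k)$. For all $q>0$ and $0<r<1$,*
$$\int_{\mathbb T}|f(r\zeta)|^q\,d\sigma(\zeta)\ge\int_{\mathbb T}|f_n(r\zeta)|^q\,d\sigma(\zeta).$$
*If the $c_k$ are real and equality holds for one pair $(q,r)$, then $f(z)=nz^{n-1}/(z^n-c)$ for some $c\in\mathbb T$.*

*Proof.* Put $S(z)=zf(z)/n$ and $S_0(z)=z^n/(z^n-1)$, and let $p(z)=\prod_k(z-z_k)$. Then $S=N/p$, where $N$ is monic of degree $n$ and $N(0)=0$.

For $w\in\mathbb C$, the polynomial $N-wp$ has constant term of modulus $|w|$, and its coefficient of $z^n$ is $1-w$. Also $\int\log|p(r\zeta)|\,d\sigma=0$. Jensen's formula therefore gives
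$$\int_{\mathbb T}\log|S(r\zeta)-w|\,d\sigma(\zeta)\ge\log\max\{|w|,\ r^n|1-w|\}.\tag{8}$$
For $S_0$ the corresponding polynomial is $(1-w)z^n+w$, so (8) is an equality. Let $\Delta(w)\ge0$ be the difference between the two sides of (8) for $S$.

For $s\in\mathbb C$ and $t>0$, we have
$$\log^+\frac{|s|}t=\int_{\mathbb T}\log|s-t\omega|\,d\sigma(\omega)-\log t,\qquad|s|^q=q^2\int_0^\infty t^{q-1}\log^+\frac{|s|}t\,dt .$$
Consequently,
$$\int_{\mathbb T}\big(|S(r\zeta)|^q-|S_0(r\zeta)|^q\big)\,d\sigma(\zeta)=q^2\int_0^\infty t^{q-1}\int_{\mathbb T}\Delta(t\omega)\,d\sigma(\omega)\,dt\ \ge\ 0 ,$$
which is the desired inequality.

Suppose now that equality holds, so that $\Delta=0$ almost everywhere. We claim that $|S|=r^n|1-S|$ on the circle $|z|=r$.

If $|S|>r^n|1-S|$ at a point of this circle, the same holds on a nonempty open set $U\subset\{|z|<r\}$. For $w\in S(U)$, the maximum in (8) is $|w|$, and $N-wp$ has a root of modulus less than $r$. Thus $\Delta>0$ on the open set $S(U)$, a contradiction. If $|S|<r^n|1-S|$ at a point of the circle, choose $U\subset\{r<|z|<1\}$ instead. Now the maximum is $r^n|1-w|$, and a root of modulus greater than $r$ again makes (8) strict. This proves the claim.

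So the rational function $B=S/(S-1)$ has modulus $r^n$ on $|z|=r$. If the $c_k$ are real, then $\operatorname{Re}S=1/2$ on $\mathbb T$ away from the poles, and so $|B|=1$ on $\mathbb T$. Reflecting in the two circles gives $B(r^2z)=r^{2n}B(z)$. The Taylor expansion at $0$ then shows that $B(z)=z^n/c$ with $|c|=1$. Hence $S(z)=z^n/(z^n-c)$. ∎

Integrating over $r$ gives the result for weighted spaces.

**Corollary 9.** *Let $q>0$, and let $h\ge0$ be a measurable function on $(0,1)$ with $0<\int_{\mathbb D}|f_n|^q\,h(|z|)\,dA<\infty$. Among all systems of $n$ real charges on $\mathbb T$ with total charge $n$, the integral $\int_{\mathbb D}|f|^q\,h(|z|)\,dA$ is minimized exactly by unit charges at the vertices of a regular $n$-gon.*

## 6 Analytic Jordan curves

Let $\Gamma$ be an analytic Jordan curve, with interior $D$ and length $|\Gamma|$. Define
$$C_n(\Gamma)=\inf_{z_1,\dots,z_n\in\Gamma}\int_D\Big|\sum_{k=1}^n\frac1{z-z_k}\Big|\,dA(z).$$
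Let $\Psi$ map the exterior of $\mathbb T$ conformally onto the exterior of $\Gamma$, with $\Psi(\infty)=\infty$. The images of the $n$th roots of unity under $\Psi$ are the *Fejér points* of $\Gamma$. They are not evenly spaced along the curve, yet the limiting minimum depends only on its length.

**Theorem 10.** *For every analytic Jordan curve $\Gamma$,*
$$\lim_{n\to\infty}C_n(\Gamma)=\frac{4\mathsf G}\pi\,|\Gamma| ,$$
*and the integrals for the Fejér points converge to the same limit.*

The conformal map introduces a weight that is not radial. The next lemma shows that the folding can still be used when $n$ is large.

**Lemma 11.** *For each $n$ in an infinite set of positive integers, let $w_1,\dots,w_n\in\mathbb T$ be points depending on $n$, and put $S_n(w)=\sum_kw/(w-w_k)$. Assume that $\frac1n\sum_k\delta_{w_k}\to\sigma$ weakly. Then, for every $0<\rho<1$ and every continuous $W>0$ on $\mathbb T$,*
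$$\liminf_{n\to\infty}\frac1n\int_{\mathbb T}W(\zeta)\,|S_n(\rho^{1/n}\zeta)|\,d\sigma(\zeta)\ge\rho K(\rho)\int_{\mathbb T}W\,d\sigma .$$

*Proof.* By approximation from below, we may assume that $W$ is a Laurent polynomial that is positive on $\mathbb T$. Put $a_k=\rho^{-1/n}w_k$, so that $S_n(\rho^{1/n}\zeta)=\sum_k\kappa_{a_k}(\zeta)$. Let $\beta_n$ and $b_n$ be given by (5) for these points.

We first check that $b_n\to0$ locally uniformly in $\mathbb D$. For $z\in\mathbb D$,
$$1-\Big|\frac{1-\bar a_kz}{a_k-z}\Big|^2=(\rho^{-2/n}-1)\,\frac{1-|z|^2}{|a_k-z|^2}.$$
Since the Poisson kernel has mean one, it follows that
$$\log|\beta_n(z)|=\frac{\log\rho}n\sum_k\frac{1-|z|^2}{|w_k-z|^2}+o(1)\longrightarrow\log\rho .$$
Every locally uniform limit of a subsequence of $\beta_n$ thus has constant modulus and takes the value $\rho$ at $0$. By Montel's theorem, $\beta_n\to\rho$, and so $b_n\to0$.

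Let $T_n(\zeta)=\frac1n\sum_k\big(W(\zeta)-W(a_k)\big)\kappa_{a_k}(\zeta)$. Lemmas 2 and 5(i) give
$$\frac1n\int_{\mathbb T}(g_\rho\circ b_n)\,W\sum_k\kappa_{a_k}\,d\sigma=\rho K(\rho)\cdot\frac1n\sum_kW(a_k)+\int_{\mathbb T}(g_\rho\circ b_n)\,T_n\,d\sigma .\tag{9}$$
The modulus of the left side is at most the normalized integral in the statement. The first term on the right tends to $\rho K(\rho)\int W\,d\sigma$. It remains to show that the last term tends to zero.

For $j\ge1$, we have
$$(\zeta^j-a^j)\,\kappa_a(\zeta)=\sum_{i=0}^{j-1}\zeta^{j-i}a^i,\qquad(\zeta^{-j}-a^{-j})\,\kappa_a(\zeta)=-\sum_{i=0}^{j-1}\zeta^{-i}a^{i-j}.$$
As $\frac1n\sum_ka_k^i\to0$ for every integer $i\ne0$, the functions $T_n$ converge uniformly to the part of $W$ with positive exponents. So it suffices to prove that $\int(g_\rho\circ b_n)\,\zeta^j\,d\sigma\to0$ for each $j\ge1$.

By uniform approximation, we may replace $g_\rho$ by a monomial $\zeta^l$. If $l\ge0$, the integral is zero. If $l<0$, it is the conjugate of the $j$th Taylor coefficient of $b_n^{|l|}$, which tends to zero. ∎

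*Proof of Theorem 10.* Since $\Gamma$ is analytic, $\Psi$ extends univalently to $\{|w|>r_0\}$ for some $0<r_0<1$, and it maps $\{r_0<|w|<1\}$ into $D$. The function
$$L(w,v)=\frac{w\Psi'(w)}{\Psi(w)-\Psi(v)}-\frac w{w-v}$$
is holomorphic for $|w|,|v|>r_0$, and it vanishes at $v=\infty$. In particular, $\int_{\mathbb T}L(w,v)\,d\sigma(v)=0$.

For charges $z_k=\Psi(w_k)$ with $w_k\in\mathbb T$, put $L_n(w)=\sum_kL(w,w_k)$. Then $w\Psi'(w)f(\Psi(w))=S_n(w)+L_n(w)$. Hence, for $r_0<t<1$,
$$\int_{\Psi(\{t<|w|<1\})}|f|\,dA=2\pi\int_t^1\int_{\mathbb T}\big|S_n(r\zeta)+L_n(r\zeta)\big|\,|\Psi'(r\zeta)|\,d\sigma(\zeta)\,dr.\tag{10}$$
Note also that $2\pi\int_{\mathbb T}|\Psi'|\,d\sigma=|\Gamma|$.

**Upper bound.** Let the $w_k$ be the $n$th roots of unity, and fix $r_0<t<s<1$. If $H$ is holomorphic on $\{|v|\ge s\}$ and vanishes at infinity, its Laurent expansion gives
$$\Big|\sum_kH(w_k)\Big|\le\frac{ns^n}{1-s^n}\max_{|v|=s}|H(v)| .$$
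Taking $H=L(w,\cdot)$ shows that $L_n\to0$ uniformly on $\{t\le|w|\le1\}$. Taking $H=1/(z-\Psi(\cdot))$ shows that $f\to0$ uniformly on the compact set $D\setminus\Psi(\{|w|>t\})$.

Here $S_n(w)=nw^n/(w^n-1)$. Substituting $\rho=r^n$ in (10), we get
$$\int_D|f|\,dA=2\pi\int_{t^n}^1\rho^{1/n}\int_{\mathbb T}\frac{|\Psi'(\rho^{1/n}\zeta)|}{|1-\rho\zeta^n|}\,d\sigma(\zeta)\,d\rho+o(1).$$
The inner integral is at most a constant times $K(\rho)$. For fixed $\rho$ it tends to $K(\rho)\int|\Psi'|\,d\sigma$, by the Riemann–Lebesgue lemma. Dominated convergence and (3) give the limit $4\mathsf G|\Gamma|/\pi$.

**Lower bound.** Along a subsequence, choose configurations whose integrals tend to $\liminf C_n(\Gamma)$. These integrals are bounded, by the first part.

Fix $z_0\in D$. Each derivative of $f$ at $z_0$ is bounded in terms of $\int_D|f|\,dA$, so
$$\frac1n\sum_k(z_k-z_0)^{-j}\longrightarrow0\qquad\text{for all }j\ge1 .$$
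For $l\ge1$, the function $(\Psi^{-1})^{-l}$ is holomorphic near the closed exterior of $\Gamma$ and vanishes at infinity. By Runge's theorem, it is a uniform limit on $\Gamma$ of polynomials in $1/(z-z_0)$ without constant term. Therefore $\frac1n\sum_kw_k^{-l}\to0$ for all $l\ge1$, which means that $\frac1n\sum_k\delta_{w_k}\to\sigma$. It follows that $L_n=o(n)$ uniformly near $\mathbb T$.

Fix $0<\varepsilon<1$, and take $t=\varepsilon^{1/n}$ in (10). The annulus has width $O(1/n)$, so removing $L_n$ changes the integral by $o(1)$. On this annulus, $|\Psi'(r\zeta)|=(1+o(1))|\Psi'(\zeta)|$ uniformly. Substitute $r=\rho^{1/n}$, so that $dr=\rho^{1/n-1}\,d\rho/n$. Fatou's lemma and Lemma 11, with $W=|\Psi'|$, give
$$\liminf_{n\to\infty}C_n(\Gamma)\ge|\Gamma|\int_\varepsilon^1K(\rho)\,d\rho .$$
Let $\varepsilon\to0$ and use (3). ∎

## 7 Future research

Theorem 1 allows charges inside the disc, and Theorem 8 allows them to be unequal. We do not know whether the polygon remains optimal when both freedoms are granted to positive charges. Our argument does not cover this case: the growth of $\rho(r)$ is governed by the number of outer charges, while the estimate in Lemma 6 would involve their sum. One may also ask for a version of Theorem 1 with exponents other than $1$.

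The limit in Theorem 10 makes sense for every rectifiable Jordan curve. It would be interesting to know how much smoothness the theorem needs, and in particular whether corners can change the constant.

In dimension three or more, we know of no maps that play the role of those in Lemma 4. Finding the sharp asymptotic constant for charges on a sphere seems to require a different idea.
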